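# Homotopy Types of Real Rational Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which homotopy types occur among the real loci of smooth projective rational varieties. We prove that, in any prescribed range of degrees, every suspension of a finite complex occurs, and every simply connected finite complex occurs once 2 is inverted. In particular, rationality imposes no condition on the cohomology ring with coefficients in $\mathbf Z[1/2]$, or on the simply connected rational homotopy type, that is valid independently of the dimension. Given $d$, our varieties can be chosen so that every continuous map into them, from a compact real algebraic set of dimension at most $d$, is a limit of regular maps.

**Contents**

1. Introduction
2. Rational varieties and regular maps
3. Maps with highly connected fibres
4. Two Hermitian quadrics
5. Realizable homotopy types

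## 1. Introduction

To do topology with algebraic maps, one must first choose their targets. The Nash–Tognoli theorem gives every closed manifold an algebraic model. But this model may contain no rational curve, and then all regular maps from a sphere into it are constant. The same is true of continuous rational maps, which were studied by Kucharz [Ku1] and developed into regulous geometry by Fichou, Huisman, Mangolte and Monnier [FHMM].

Rational varieties are much better targets, because for them approximation reduces to homotopy [Ku2, Ba1, Ba2]. One therefore wants to know how much topology they can carry. Nash asked whether every closed connected manifold has a rational model [Na]. For smooth projective varieties the answer is negative. This is due to Comessatti for surfaces, to Kollár for threefolds [Ko1], and to Viterbo in higher dimensions [Kh]. We show that the homotopy-theoretic form of the question has a positive answer after one suspension, and also away from the prime 2.

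Let us fix the terms. A *compact rational variety* is a compact nonsingular irreducible real algebraic set that is birational to some $\mathbf R^n$. Equivalently, it is the real locus of a smooth projective variety that is rational over $\mathbf R$. We call it *$d$-flexible* if every continuous map into it, from a compact real algebraic set of dimension at most $d$, is a uniform limit of regular maps. This is a strong condition. The unit sphere $S^2$ is not $2$-flexible, since all regular maps $S^1\times S^1\to S^2$ are null-homotopic [BK1]. Finally, a map between connected spaces is *$d$-connected* if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$.

Our first result involves no localization (Theorem 5.1).

> *For every nonempty finite complex $A$ and every $d$, there is a $d$-flexible compact rational variety with a $d$-connected map to the suspension $\Sigma A$.*

Thus all stable homotopy types of finite complexes occur, in any range. Cup products vanish in a suspension. The second and main result deals with unstable phenomena (Theorem 5.8).

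> *For every simply connected finite complex $K$ and every $d$, there are a simply connected, $d$-flexible, compact rational variety $X$ and a map $X\to K$ that induces isomorphisms*
> $$\pi_i(X)\otimes\mathbf Z[1/2]\;\cong\;\pi_i(K)\otimes\mathbf Z[1/2],\qquad 2\le i<d.$$

For a connected complex with arbitrary fundamental group we obtain the homological form of this statement (Theorem 5.9). So the $\mathbf Z[1/2]$-cohomology ring of any connected finite complex is, in any range, that of a compact rational variety. Over $\mathbf C$ the situation is quite different, since smooth projective varieties are formal [DGMS].

These results do not settle every stable form of Nash's question. The dimension of $X$ is large, and we do not prescribe its topology in degrees $\ge d$. We do not know whether 2 has to be inverted, nor whether every closed connected manifold acquires a nonsingular rational model after multiplication by a sphere.

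The proof starts from the function
$$\frac{z^2}{|z|^2},\qquad z\in\mathbf C=\mathbf R^2.$$
It is rational and bounded, but it is not regulous. We use it to write down a rational section of a family of intersections of two Hermitian quadrics. The section makes the total space rational. Because the section is discontinuous, the total space is free to lose homotopy that the base has. The outcome is an operation that replaces a cell by the mapping cylinder of a map of degree 2. Away from 2, this amounts to deleting the cell.

Section 2 collects the algebraic results that we quote. Section 3 shows that a highly connected map can be replaced by a map with highly connected fibres. Section 4 contains the geometric construction, and Section 5 the realization theorems and some examples.

The earlier positive results on Nash's question that we know of relax the geometry. They allow singularities or nonprojective varieties in dimension three [BM, Ko2], or they use differentiable blow-ups and blow-downs [Mi]. Among smooth projective rational varieties, particular families were known to have complicated real loci. Real toric manifolds can have any odd torsion [CP], and their suspensions split at odd primes [CKT]. Real moduli spaces of pointed rational curves need not be formal [EHKR]. To our knowledge, there was no realization theorem for arbitrary cohomology rings or homotopy types.

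## 2. Rational varieties and regular maps

### Conventions

Real algebraic sets and regular maps are understood as in [BCR]. We regard $\mathbf C^k$ as the real algebraic set $\mathbf R^{2k}$, and we write $D\subset\mathbf C$ for the closed unit disc. Semialgebraic maps are assumed to be continuous. A *complex* is a finite CW complex, and a *polyhedron* is the realization of a finite simplicial complex. Compact semialgebraic sets are identified with polyhedra by triangulation. Throughout, $d\ge2$ is an integer.

**Definition 2.1.** A *compact rational variety* is a compact nonsingular irreducible real algebraic set having a nonempty Zariski open subset that is biregularly isomorphic to a Zariski open subset of some $\mathbf R^n$.

By resolution of singularities, such a set is the whole real locus of a smooth projective variety birational to $\mathbf P^n$ over $\mathbf R$ [Man, Theorem 2.3.7].

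### Approximation

The following result combines [Ba1, Theorem 1.3] with the main theorem of [Ba2]. For homogeneous targets, the analogous statement is due to Bochnak and Kucharz [BK2].

**Theorem 2.2 (Banecki).** *Let $W$ be a compact real algebraic set and $X$ a compact rational variety. A continuous map $W\to X$ that is homotopic to a regular map is a uniform limit of regular maps.*

**Definition 2.3.** A compact rational variety $X$ is *$d$-flexible* if every continuous map $W\to X$, where $W$ is a compact real algebraic set of dimension at most $d$, is a uniform limit of regular maps.

A point is $d$-flexible. By Theorem 2.2, so is the unit sphere $S^{d+1}$. A product of $d$-flexible varieties is $d$-flexible.

**Definition 2.4.** Let $K$ be a connected space with the homotopy type of a complex. We say that $K$ is *realizable* if, for every $d$, there are a $d$-flexible compact rational variety $X$ and a $d$-connected map $X\to K$.

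This property depends only on the homotopy type of $K$. Contractible complexes have it.

### Sums of squares

**Theorem 2.5 (Mahé [Mah]).** *There is an integer $\sigma(d)$ with the following property. In every finitely generated $\mathbf R$-algebra of dimension at most $d$ without real points, $-1$ is a sum of $\sigma(d)$ squares.*

We need the following known consequence.

**Corollary 2.6.** *There is an integer $p(d)$ such that every strictly positive regular function on a real algebraic set $W$ of dimension at most $d$ is a sum of $p(d)$ squares of regular functions.*

*Proof.* After multiplying by the square of a denominator, we may assume that the function $g$ belongs to the ring $\mathcal P(W)$ of polynomial functions. The algebra $\mathcal P(W)[t]/(t^2+g)$ has no real point. So we can write $-1=\sum_{i=1}^{\sigma(d)}(u_i+v_it)^2$ in it, which gives
$$1+\sum u_i^2=g\sum v_i^2.$$
Hence $v=\sum v_i^2$ has no zero on $W$, and $g=(1+\sum u_i^2)\,v/v^2$. Take $p(d)=\sigma(d)(\sigma(d)+1)$. ∎

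## 3. Maps with highly connected fibres

A $d$-connected map need not remain $d$-connected over a subset of its target. We need a stronger notion that is preserved by base change.

**Definition 3.1.** A semialgebraic map between locally compact semialgebraic sets is a *$d$-collapse* if it is proper and surjective, and all its fibres are $(d-1)$-connected.

**Lemma 3.2.** *A $d$-collapse with connected target is a $d$-connected map. A composite of $d$-collapses is a $d$-collapse.*

*Proof.* The source, the target and the fibres are locally compact, locally contractible, separable metric spaces. The first assertion is then Smale's Vietoris theorem for homotopy [Sm]. For the second, apply the first assertion to the restriction of the first map over a fibre of the second. ∎

**Lemma 3.3.** *Let $K$ and $K'$ be simple homotopy equivalent polyhedra. For some $m$ there is a $d$-collapse $K\times[0,1]^m\to K'$.*

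*Proof.* The two polyhedra are joined by a sequence of elementary simplicial collapses and expansions [Wh]. By Lemma 3.2 it suffices to treat one such move.

An elementary collapse is realized by a piecewise linear retraction whose fibres are points or segments.

For an elementary expansion, $K'$ is the union of $K$ and a simplex that meets $K$ in a ball $B$ of its boundary. So $K'$ is piecewise linearly homeomorphic to $(K\times\{0\})\cup(B\times[0,1])$. After subdivision, $K\times[0,1]$ collapses simplicially onto this subpolyhedron, and the first case applies. ∎

The next statement is an elementary relative of the theorem of Bestvina and Walsh on $UV^k$-maps; see [Fe].

**Proposition 3.4.** *Let $f\colon Y\to K$ be a $d$-connected map of connected polyhedra. For some $m$ there is a $d$-collapse*
$$Y\times(S^{d+1})^m\longrightarrow K.$$

*Proof.* We may assume that $f$ is cellular. Its mapping cylinder $M$ has the simple homotopy type of $K$, and the pair $(M,Y)$ is $d$-connected. By cell trading [Co, §7], $M$ has the simple homotopy type of a complex obtained from $Y$ by attaching cells of dimension at least $d+1$.

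Using simplicial approximation, we therefore find polyhedra $Y=Y_0,Y_1,\dots,Y_r$ with two properties. The last one is simple homotopy equivalent to $K$. Each $Y_i$ is the simplicial mapping cone of a map $S_i\to Y_{i-1}$, where $S_i$ is a sphere of dimension at least $d$.

Let $M_i$ be the simplicial mapping cylinder of this map, with a collar $S_i\times[0,1]$ added along its free end. It is simple homotopy equivalent to $Y_{i-1}$. Sending $S_i\times\{1\}$ to the vertex of the cone gives a semialgebraic map $M_i\to Y_i$. One fibre of this map is $S_i$ and the others are points, so it is a $d$-collapse.

Lemmas 3.2 and 3.3 now provide a $d$-collapse $Y\times[0,1]^m\to K$. To finish, note that a height function $S^{d+1}\to[0,1]$ is a $d$-collapse. ∎

## 4. Two Hermitian quadrics

### The construction and its rationality

Let $Y$ be a compact rational variety and $k\ge1$ an integer. Let $z\colon Y\to\mathbf C$ and $s\colon Y\to\mathbf R$ be polynomial maps. For $y\in Y$ and $\theta\in\mathbf C$, put
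$$\ell(y,\theta)=|\theta-z(y)^2|^2-\Bigl(\tfrac35+|z(y)|^2\Bigr)^2+s(y)^2.\tag{1}$$
Consider the compact real algebraic set
$$X=\bigl\{(y,\theta,a,b)\in Y\times\mathbf C\times\mathbf C^k\times\mathbf C^k:\ |\theta|^2+|a|^2=1,\ \ |b|^2=\ell(y,\theta)\bigr\}.\tag{2}$$
We call $(z,s)$ *admissible* if the following conditions hold.

1. The function $z$ is not identically zero, and $s>0$.
2. Zero is a regular value of $\ell-|b|^2$ on $Y\times S^{2k+1}\times\mathbf C^k$.
3. The set $X$ is connected.

In that case $X$ is nonsingular and irreducible, of dimension $\dim Y+4k$.

Encoding an inequality by a sum of many squares, as in (2), is a standard way of obtaining highly connected fibres. What matters here is that rationality is preserved. The proof is a Hermitian form of the classical projection of an intersection of two quadrics from a line. See [HKT] for the rationality of such intersections over $\mathbf R$.

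**Proposition 4.1.** *If $(z,s)$ is admissible, then $X$ is a compact rational variety.*

*Proof.* Let $e$ be the first basis vector of $\mathbf C^k$. Over the Zariski open set $\{z\ne0\}$ of $Y$, put
$$\theta_0=-\frac35\,\frac{z^2}{|z|^2},\qquad a_0=\frac45\,e,\qquad b_0=s\,e.\tag{3}$$
We have $|\theta_0|=\frac35$ and $|\theta_0-z^2|=\frac35+|z|^2$. So (3) is a section of $X\to Y$ over this open set.

Write $(\theta,a,b)=(\theta_0,a_0,b_0)+\xi$, with $\xi=(\tau,\alpha,\beta)\in\mathbf C\times\mathbf C^k\times\mathbf C^k$. The equations of $X$ become
$$2\operatorname{Re}L_j(\xi)+h_j(\xi)=0,\qquad j=1,2,\tag{4}$$
where
$$L_1(\xi)=\bar\theta_0\tau+\tfrac45\alpha_1,\qquad h_1(\xi)=|\tau|^2+|\alpha|^2,$$
$$L_2(\xi)=\overline{(\theta_0-z^2)}\,\tau-s\beta_1,\qquad h_2(\xi)=|\tau|^2-|\beta|^2.$$
The forms $L_j$ are complex linear, and the forms $h_j$ are Hermitian.

Let $\Omega\subset X$ be the Zariski open set on which $z\neq0$ and $\operatorname{Im}\bigl(L_2(\xi)\overline{L_1(\xi)}\bigr)\ne0$. Let
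$$\Omega'=\bigl\{(y,\delta)\in Y\times\mathbf C^{2k+1}:\ z(y)\ne0,\ \ L_1(\delta)=1,\ \ \operatorname{Im}L_2(\delta)\ne0\bigr\}.$$
The equation $L_1(\delta)=1$ can be solved for the coordinate $\alpha_1$. So $\Omega'$ is biregularly isomorphic to a Zariski open subset of $Y\times\mathbf C^{2k}$. It is nonempty because $s\ne0$.

We claim that the regular map
$$\Omega\longrightarrow\Omega',\qquad (y,\xi)\longmapsto\bigl(y,\ \xi/L_1(\xi)\bigr),$$
is biregular. A preimage of $(y,\delta)$ must have the form $\xi=\delta/\mu$ with $\mu\in\mathbf C^*$. After multiplication by $|\mu|^2$, equations (4) read
$$2\operatorname{Re}\mu=-h_1(\delta),\qquad 2\operatorname{Re}\bigl(\bar\mu L_2(\delta)\bigr)=-h_2(\delta).$$
This is a real linear system in $(\operatorname{Re}\mu,\operatorname{Im}\mu)$, with determinant $4\operatorname{Im}L_2(\delta)\neq0$. It has a unique solution, which is regular on $\Omega'$. Since $L_1(\delta)=1$, we have $h_1(\delta)>0$, and hence $\mu\ne0$. This proves the claim, and $X$ is birational to $Y\times\mathbf R^{4k}$. ∎

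### Flexibility

**Proposition 4.2.** *Suppose that $(z,s)$ is admissible, that $Y$ is $d$-flexible, and that $2k\ge\max(d+2,p(d))$. Then $X$ is $d$-flexible.*

*Proof.* Let $f\colon W\to X$ be continuous, where $W$ is a compact real algebraic set of dimension at most $d$.

The subset $\{a=0\}$ of $X$ maps to $Y\times S^1$ with fibres of dimension at most $2k-1$. The subset $\{b=0\}$ is a smooth hypersurface of $Y\times S^{2k+1}$, or is empty. Both therefore have codimension at least $2k>d$ in $X$. By general position, we may assume after a homotopy that $f$ avoids them.

Their complement is homeomorphic to $E^\circ\times S^{2k-1}\times S^{2k-1}$, where
$$E^\circ=\{(y,\theta)\in Y\times\mathbf C:\ |\theta|<1,\ \ell(y,\theta)>0\}.$$
This set is open in $Y\times\mathbf C$. By the flexibility of $Y$ and the Weierstrass theorem, the $E^\circ$-component of $f$ is homotopic in $E^\circ$ to a regular map $(y',\theta')$. Corollary 2.6 gives regular maps $a',b'\colon W\to\mathbf C^k$ with
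$$|a'|^2=1-|\theta'|^2,\qquad |b'|^2=\ell(y',\theta').$$
Every map $W\to S^{2k-1}$ is null-homotopic, because $d<2k-1$. So the regular map $(y',\theta',a',b')$ is homotopic to $f$. We conclude by Proposition 4.1 and Theorem 2.2. ∎

### Removing the graph of a square

**Notation 4.3.** Let $K$ be a compact connected semialgebraic set, $Z\subset K$ a closed semialgebraic subset, and $z\colon K\to D$ a semialgebraic map. We put
$$T(K,Z,z)=(K\times D)\setminus\{(x,z(x)^2):x\in Z\}.$$

This is a locally compact semialgebraic set. It is connected, because its projection to $K$ is open and has nonempty connected fibres.

We will use the fact that every closed semialgebraic subset of $\mathbf R^n$ is the zero set of a semialgebraic function of class $C^1$ [DM, 4.22].

**Lemma 4.4.** *In Notation 4.3, suppose that $K=Y$ is a nonsingular real algebraic set. Then there is a semialgebraic map $z_1\colon Y\to D$ of class $C^1$ such that $T(Y,Z,z_1)$ is homeomorphic to $T(Y,Z,z)$.*

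*Proof.* Let $Y_1=\{|z|=1\}$, and let $h$ be a semialgebraic $C^1$ function on $Y$ with zero set $Y_1$. Choose a polynomial map $q\colon Y\to\mathbf C$ with $|q-z|<1$. It does not vanish on $Y_1$, so we may put
$$z_1=\frac{q}{\sqrt{|q|^2+h^2}}.$$
This map has modulus $1$ on $Y_1$, and modulus less than $1$ elsewhere.

On $Y_1$ the quotient $z_1/z$ has positive real part. It is therefore the restriction of $e^{i\gamma}$ for some continuous function $\gamma\colon Y\to\mathbf R$. Put $w=e^{2i\gamma}z^2$ and $w_1=z_1^2$. A fibrewise rotation of $Y\times D$ carries the graph of $z^2$ to the graph of $w$.

The maps $w$ and $w_1$ agree on $Y_1$. Elsewhere both take values in the interior of $D$. For $y\notin Y_1$, define a homeomorphism $\Phi_y$ of $D$ by
$$\Phi_y\bigl((1-t)w(y)+tu\bigr)=(1-t)w_1(y)+tu,\qquad |u|=1,\quad 0\le t\le1.$$
For $y\in Y_1$, let $\Phi_y$ be the identity. Since $\Phi_y$ moves points by at most $|w(y)-w_1(y)|$, these maps form a homeomorphism of $Y\times D$ over $Y$. It carries the graph of $w$ to the graph of $w_1$. ∎

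**Theorem 4.5.** *If $K$ is realizable, then so is $T(K,Z,z)$.*

*Proof.* Fix $d$, and choose $k$ with $2k\ge\max(d+2,p(d))$. By Proposition 3.4, there are a $d$-flexible compact rational variety $Y$ and a $d$-collapse $c\colon Y\to K$. Put $Z'=c^{-1}(Z)$. The induced map
$$T(Y,Z',z\circ c)\longrightarrow T(K,Z,z)$$
is a base change of $c$, so it is a $d$-collapse and hence $d$-connected. By Lemma 4.4, its source is homeomorphic to $T(Y,Z',z_1)$, with $z_1$ semialgebraic of class $C^1$.

Let $g$ be a semialgebraic $C^1$ function on $Y$ with zero set $Z'$. On $Y\times D$, put
$$G(y,\theta)=|\theta-z_1(y)^2|^2+g(y)^2.$$
Then $T(Y,Z',z_1)=\{G>0\}$. Every sufficiently small $\varepsilon\in(0,9/25)$ has the following two properties.

- The set $E=\{G\ge\varepsilon\}$ is a deformation retract of $\{G>0\}$. This follows from semialgebraic triviality [BCR, §9.3].
- The number $\varepsilon$ is a regular value of $G-|b|^2$ on $Y\times S^{2k+1}\times\mathbf C^k$. Indeed, a semialgebraic $C^1$ function has only finitely many critical values.

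Fix such an $\varepsilon$, and put
$$s_1=\sqrt{\bigl(\tfrac35+|z_1|^2\bigr)^2+g^2-\varepsilon}.$$
This is a strictly positive $C^1$ function. For the pair $(z_1,s_1)$, formula (1) gives $\ell=G-\varepsilon$. So formula (2) defines a compact $C^1$ manifold $X_1$.

The map $(y,\theta,a,b)\mapsto(y,\theta)$ sends $X_1$ onto $E$. Each fibre is a product of two factors, each of which is a point or a sphere of dimension $2k-1$. This map is therefore a $d$-collapse. Consequently $X_1$ is connected and has a $d$-connected map to $T(K,Z,z)$.

Now approximate $(z_1,s_1)$ in the $C^1$ topology by polynomial maps $(z_2,s_2)$, with $z_2$ not identically zero. The corresponding sets (2) stay in a fixed compact set, and $X_1$ is a regular level set. So, for a close enough approximation, $(z_2,s_2)$ is admissible and defines a set $X$ homeomorphic to $X_1$. By Propositions 4.1 and 4.2, $X$ is a $d$-flexible compact rational variety. ∎

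**Remark 4.6.** The square in Theorem 4.5 comes from (3): the function $z^2/|z|^2$ is rational, whereas $z/|z|$ is not. This is the only reason why 2 is inverted below. It is also essential that (3) is allowed to be discontinuous. With a regulous section, $Y$ would be a retract of $X$, and no homotopy class of $Y$ could be lost.

## 5. Realizable homotopy types

### Suspensions

**Theorem 5.1.** *The suspension of every nonempty complex $A$ is realizable.*

*Proof.* We may assume that $A$ is a polyhedron. Let $K$ be the cone over $A$. It is contractible, hence realizable. Let $z\colon K\to[0,1]$ be the cone coordinate, equal to $0$ on $A$ and to $1$ at the apex. Let $U$ be the open star in $K$ of a vertex of $A$. It is contractible and contained in $\{z<1\}$.

By Theorem 4.5, the space $T=T(K,K\setminus U,z)$ is realizable. We determine its homotopy type.

Let $T^+$, $T^-$ and $T^0$ be the subsets of $T$ on which $\operatorname{Im}\theta$ is nonnegative, nonpositive and zero, respectively. All the removed points have $\theta$ real. Moving $\theta$ along a segment to $\pm i$ therefore retracts $T^\pm$ by deformation onto a copy of $K$. Thus $T$ is the union of two contractible closed semialgebraic subsets with intersection $T^0$. It follows that $T\simeq\Sigma T^0$.

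Next, $T^0\subset K\times[-1,1]$ is the union of the two open sets
$$\{\theta<z^2\}\cup\bigl(U\times[-1,1]\bigr)\qquad\text{and}\qquad\{\theta>z^2\}\cup\bigl(U\times[-1,1]\bigr).$$
The first retracts by deformation onto $K\times\{-1\}$, so it is contractible. The second retracts by deformation onto $\{z<1\}\times\{1\}$, which is homotopy equivalent to $A$. Their intersection $U\times[-1,1]$ is contractible. Hence $T^0\simeq A$. ∎

**Corollary 5.2.** *Let $G_2,\dots,G_n$ be finitely generated abelian groups. There is a simply connected compact rational variety $X$ with $H_i(X;\mathbf Z)\cong G_i$ for $2\le i\le n$.*

*Proof.* Apply Theorem 5.1 to a connected complex $A$ with $H_{i-1}(A;\mathbf Z)\cong G_i$, and take $d>n$. ∎

### Halving an attaching map

Let $R$ be a connected complex and $\varphi\colon S^n\to R$ a map, with $n\ge1$. We denote by $R_\varphi$ the homotopy pushout of
$$R\xleftarrow{\ \varphi\ }S^n\xrightarrow{\ 2\ }S^n,$$
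where the second map has degree 2. For $n=1$, this is $R$ with a Möbius band attached along $\varphi$. In all cases, the inclusion $R\subset R_\varphi$ is an isomorphism on homology with coefficients in $\mathbf Z[1/2]$.

**Proposition 5.3.** *If $R\cup_\varphi e^{n+1}$ is realizable, then so is $R_\varphi$.*

*Proof.* We may assume that $R$ is a polyhedron and that $\varphi$ is a piecewise linear embedding. Write $K=R\cup Q$, where $Q$ is the attached cell and $R\cap Q=\partial Q$. Identify $Q$ semialgebraically with
$$\{(\zeta,v)\in\mathbf C\times\mathbf R^{n-1}:\ |\zeta|\le2,\ |v|\le1\}.$$
Let $Z=\{(\zeta,0):|\zeta|\le1\}$. By the semialgebraic Tietze theorem [BCR, Proposition 2.6.9], the function $\zeta$ on $Z$ extends to a semialgebraic map $z\colon K\to D$. Theorem 4.5 shows that $T=T(K,Z,z)$ is realizable.

On $V=\mathbf C\times\mathbf R^{n-1}\times\mathbf C$, consider the map
$$\psi(\zeta,v,\theta)=(\zeta^2-\theta,\ v)\in\mathbf R^{n+1}.$$
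The space $T$ is the union of $R\times D$ and $(Q\times D)\setminus\psi^{-1}(0)$, glued along $\partial Q\times D$.

The group $\mathbf R_{>0}$ acts on $V$ by $t\cdot(\zeta,v,\theta)=(t\zeta,tv,t^2\theta)$. This action preserves $\psi^{-1}(0)$, and
$$Q\times D=\bigl\{\max\bigl(|\zeta|/2,\ |v|,\ |\theta|^{1/2}\bigr)\le1\bigr\}.$$
So $(Q\times D)\setminus\psi^{-1}(0)$ is a deformation retract of $V\setminus\psi^{-1}(0)$. The map $(\zeta,\psi)$ is a homeomorphism from the latter space onto $\mathbf C\times(\mathbf R^{n+1}\setminus\{0\})$. Hence
$$\psi\colon(Q\times D)\setminus\psi^{-1}(0)\longrightarrow\mathbf R^{n+1}\setminus\{0\}$$
is a homotopy equivalence. Its restriction to $\partial Q\times\{0\}$ is $(\zeta,v)\mapsto(\zeta^2,v)$, which has degree 2. Therefore $T\simeq R_\varphi$. ∎

### Homotopy types away from 2

We call a map of connected complexes a *$\frac12$-equivalence* if it is an isomorphism on $\pi_1$, and on $\pi_i\otimes\mathbf Z[1/2]$ for all $i\ge2$. For a map that is an isomorphism on $\pi_1$, the second condition is equivalent to being an isomorphism on the $\mathbf Z[1/2]$-homology of the universal covers. This is Serre's form of the Whitehead theorem [Se].

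To apply Proposition 5.3 repeatedly, we need a complex whose attaching maps are divisible enough for all the steps at once.

**Definition 5.4.** Let $P$ be a simply connected complex, and let $S\subset P$ be a subcomplex that is a sphere of dimension $n\ge2$. We say that $P$ is *even along $S$* if there are a simply connected complex $R$ containing $S^n$ as a subcomplex, and a map of pairs
$$\rho\colon(R,S^n)\longrightarrow(P,S),$$
which has degree 2 on $S^n$ and induces an isomorphism $H_*(R,S^n;\mathbf Z)\cong H_*(P,S;\mathbf Z)$.

By the five lemma, such a map $\rho\colon R\to P$ is a $\frac12$-equivalence. A wedge of spheres of dimension at least 2 is even along each of its summands.

**Lemma 5.5.** *If $P$ is even along $S$ and $P/S$ is realizable, then $P$ is realizable.*

*Proof.* Let $\varphi\colon S^n\to R$ be the inclusion. The map $\rho$ induces maps
$$R\cup_\varphi e^{n+1}\simeq R/S^n\longrightarrow P/S\qquad\text{and}\qquad(R_\varphi,S)\longrightarrow(P,S).$$
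The second is the identity on $S$, and $H_*(R_\varphi,S)=H_*(R,S^n)$. So $R/S^n\to P/S$ and $R_\varphi\to P$ are integral homology isomorphisms between simply connected complexes. They are therefore homotopy equivalences, and Proposition 5.3 applies. ∎

**Lemma 5.6.** *Suppose that $P$ is even along $S$, and let $\chi\in\pi_m(P)$ with $m\ge2$. For all sufficiently large $j$, the complex $P\cup_{2^j\chi}e^{m+1}$ is even along $S$.*

*Proof.* Since $\rho$ is a $\frac12$-equivalence, for all large $j$ there is a class $\chi'\in\pi_m(R)$ with $\rho_*\chi'=2^j\chi$. Then $\rho$ extends to a map
$$R\cup_{\chi'}e^{m+1}\longrightarrow P\cup_{2^j\chi}e^{m+1}$$
of degree one on the new cell. By the five lemma, the extension is again an isomorphism on homology relative to the spheres. ∎

**Proposition 5.7.** *Let $K$ be a complex with a single vertex. There is a complex $L$ with the same $2$-skeleton as $K$, and a $\frac12$-equivalence $L\to K$, such that the quotient of $L$ by its $1$-skeleton is realizable.*

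*Proof.* List the cells of $K$ of dimension at least 2 as $e_1,\dots,e_r$, in order of nondecreasing dimension. Let $K_i$ be the union of the $1$-skeleton and $e_1,\dots,e_i$. We construct complexes $K_0=L_0\subset L_1\subset\dots\subset L_r$, where $L_i$ is obtained from $L_{i-1}$ by attaching one cell of dimension $\dim e_i$. They will have the following properties.

1. There is a $\frac12$-equivalence $f_i\colon L_i\to K_i$.
2. For $1\le b\le i$, the complex $L_i/L_{b-1}$ is even along the sphere $L_b/L_{b-1}$.

As long as $\dim e_i=2$, take $L_i=K_i$ and let $f_i$ be the identity. The quotients in property 2 are then wedges of $2$-spheres.

Suppose now that $\dim e_i=m+1\ge3$, and let $\varphi\in\pi_m(K_{i-1})$ represent the attaching map of $e_i$. By property 1, there are $\chi\in\pi_m(L_{i-1})$ and $j\ge0$ with
$$(f_{i-1})_*\chi=2^j\varphi.$$
We may multiply $\chi$ by any power of 2, increasing $j$ accordingly. Apply Lemma 5.6 to the images of $\chi$ in the finitely many quotients $L_{i-1}/L_{b-1}$. It shows that we can choose $\chi$ so that
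$$L_i=L_{i-1}\cup_\chi e^{m+1}$$
satisfies property 2 for every $b<i$. For $b=i$ the quotient is a sphere, so property 2 holds there too.

The map $f_{i-1}$ extends to a map $f_i\colon L_i\to K_i$ that wraps the new cell $2^j$ times around $e_i$. The fundamental groups are unchanged. On universal covers, the relative homology of each of the pairs $(L_i,L_{i-1})$ and $(K_i,K_{i-1})$ is a free $\mathbf Z[\pi_1]$-module of rank one, and $f_i$ induces multiplication by $2^j$. The five lemma gives property 1.

Put $L=L_r$. The point $L/L_r$ is realizable. By property 2 and Lemma 5.5, if $L/L_b$ is realizable then so is $L/L_{b-1}$. Hence $L/L_0$ is realizable. ∎

**Theorem 5.8.** *For every simply connected complex $K$, there are a realizable complex $L$ and a $\frac12$-equivalence $L\to K$. In particular, for every $d$ there are a simply connected, $d$-flexible, compact rational variety $X$ and a map $X\to K$ that is an isomorphism on $\pi_i\otimes\mathbf Z[1/2]$ for $2\le i<d$, and on $\mathbf Z[1/2]$-cohomology in degrees less than $d$.*

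*Proof.* The complex $K$ is homotopy equivalent to a complex with one vertex and no $1$-cell. Apply Proposition 5.7 to that complex. ∎

**Theorem 5.9.** *For every connected complex $K$, there are maps of complexes*
$$K\longleftarrow L\longrightarrow L',$$
*both isomorphisms on homology with coefficients in $\mathbf Z[1/2]$, such that $L'$ is realizable.*

*Proof.* After collapsing a maximal tree, we may assume that $K$ has a single vertex. Take $L\to K$ as in Proposition 5.7. A $\frac12$-equivalence is an isomorphism on $\mathbf Z[1/2]$-homology, by the spectral sequence of the universal cover.

The $1$-skeleton of $L$ is a wedge of circles $S_1,\dots,S_q$. For $0\le j\le q$, let $L^{[j]}$ be obtained from $L$ by attaching Möbius bands along $S_1,\dots,S_j$ and discs along $S_{j+1},\dots,S_q$. The complex $L^{[0]}$ is homotopy equivalent to the quotient of $L$ by its $1$-skeleton, so it is realizable. By Proposition 5.3 with $n=1$, each $L^{[j]}$ is realizable in turn. Take $L'=L^{[q]}$. ∎

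### Consequences and examples

**Corollary 5.10.** *Let $K$ be a connected complex, for instance a closed connected smooth manifold. For every $d$ there is a smooth projective variety $\mathcal X$, rational over $\mathbf R$, and a homomorphism of graded rings*
$$H^*(K;\mathbf Z[1/2])\longrightarrow H^*(\mathcal X(\mathbf R);\mathbf Z[1/2])$$
*that is bijective in degrees less than $d$. The same holds with coefficients in $\mathbf F_p$ for every odd prime $p$, compatibly with the Steenrod operations.*

*Proof.* Combine the maps of Theorem 5.9 with a $d$-connected map from a compact rational variety to $L'$. ∎

**Corollary 5.11.** *Every simply connected rational homotopy type of finite type agrees, up to any given degree, with that of a simply connected compact rational variety.*

*Proof.* Up to a given degree, such a homotopy type is that of a simply connected finite complex [Su]. Apply Theorem 5.8. ∎

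**Examples 5.12.**

- *Spheres.* Let $n\ge1$. Theorem 5.1 gives a $d$-flexible compact rational variety $X$ with a $d$-connected map to $S^n$. Let $W$ be a compact real algebraic set of dimension less than $d$. Then $[W,X]$ is the cohomotopy set $[W,S^n]$, and each of its elements is represented by a regular map $W\to X$. The obstructions to regular representability therefore depend on the chosen rational model of the homotopy type, and a suitable model removes all of them in a given range.

- *The complex projective plane.* Take $R=\mathbf P^2(\mathbf C)$, and let $\varphi$ be the inclusion of a line. Then $R\cup_\varphi e^3\simeq S^4$ is realizable. A self-map of $S^2$ of degree 2 sends the Hopf class $\eta$ to $4\eta$. So Proposition 5.3 shows that $S^2\cup_{4\eta}e^4$ is realizable. This is the simplest instance of the divisibility used in Proposition 5.7.

- *A Massey product.* Let $K=(S^3\vee S^3)\cup e^8$, where the cell is attached by the Whitehead product $[\iota_1,[\iota_1,\iota_2]]$. All cup products of classes of positive degree vanish in $K$, but there is a nonzero rational triple Massey product in degree 8. By Theorem 5.8 with $d\ge9$, there is a simply connected compact rational variety with the same rational cohomology ring as $K$ in degrees less than $d$, and with the same Massey product.
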